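\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
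\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\parskip=2mm
\parindent=0mm

\title[Bernoulli property in homogeneous sceneries]{On the Bernoulli property of random walks \\ in homogeneous sceneries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37A35, 37A17, 60G50; Secondary: 37D30, 60F17}
\keywords{random walk in random scenery, $T,T^{-1}$ transformation, Bernoulli property, horocycle flow, unipotent flow, coupling of Brownian motions}

\begin{abstract}
We prove that the random walk in the scenery given by a horocycle flow is isomorphic to a Bernoulli shift if and only if the walk is centered. The steps may be i.i.d. with finitely many values or, more generally, a H\"older cocycle over a Gibbs measure. For centered walks, horocycle flows are the only ergodic homogeneous flows on finite volume quotients of simple Lie groups with this property: in all other cases the system is not even loosely Bernoulli.
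\end{abstract}

\maketitle
\tableofcontents

\section*{\bf Introduction}

A measure preserving flow $(g_t)$ on a probability space $(E,\mu)$ can be regarded as a random scenery on the line. Let $Z_n=\sum_{k<n}\zeta\circ\theta^k$ be a walk with stationary steps, defined on a dynamical system $(\Omega,\PP,\theta)$. The walk and the scenery seen from the walker evolve under the skew product
\begin{equation}\label{defF}
F(\omega,x)=(\theta\omega,\ g_{\zeta(\omega)}x)\quad\text{on }(\Omega\times E,\ \PP\times\mu).
\end{equation}
For the simple random walk, $F$ is the $T,T^{-1}$ transformation of $T=g_1$.

Limit theorems for such systems go back to \cite{KS} and \cite{Bo}. For their multidimensional version, Cohen and Conze \cite{CC} proved a quenched functional CLT both in i.i.d. sceneries and in algebraic ones, among them diagonal flows on homogeneous spaces $G/\Gamma$. These results compare the observations of the walker with independent variables. Here we ask, for homogeneous sceneries, whether the system itself is isomorphic to an independent process, that is, whether $F$ is Bernoulli.

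The answer is known at two extremes. If the flow has positive entropy and the walk is centered, $F$ is not Bernoulli, nor even loosely Bernoulli. This is the theorem of Kalikow \cite{Kal}, extended by Rudolph \cite{Ru2}; see \cite{dHS}, \cite{DDKN} for higher dimensions and \cite{Au} for a finer invariant. A drift has the opposite effect: in an i.i.d. scenery a transient walk gives a Bernoulli system \cite{dHS}; see \cite{DQ} for exponentially mixing sceneries and \cite{Do} for generic cocycles in $\PSL(2,\R)$. At the other extreme, for isometric sceneries $F$ is Bernoulli as soon as it is weakly mixing (\cite{AS}, \cite{Ru1}).

Between the two lie the weakly mixing sceneries of zero entropy. For walks with a drift, non Bernoulli examples were given by Katok \cite{Kat} and by Kanigowski, Rodriguez Hertz and Vinhage \cite{KRV}. Dong and Kanigowski \cite{DK} proved the Bernoulli property for centered walks and `quasi-elliptic' flows, such as typical translation flows, and Nowak \cite{No} proved it for some Kochergin flows. The basic example of a mixing flow of zero entropy is the horocycle flow. To our knowledge its case was open. We prove the following.

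{\it Let $(g_t)$ be the horocycle flow on $\SL(2,\R)/\Gamma$, for any lattice $\Gamma$. Then $F$ is Bernoulli if and only if the walk is centered} (Theorems \ref{main} and \ref{drift}).

The role of the drift is therefore the reverse of its role in positive entropy. The walk can be any H\"older cocycle over a Gibbs measure which is not cohomologous to a constant. In particular the $T,T^{-1}$ transformation of a horocycle map is Bernoulli. For a smooth example, let $A$ be a hyperbolic automorphism of $\T^2$. The analytic volume preserving map $(z,x)\mapsto(Az,\,g_{b+\sin2\pi z_1}x)$ of $\T^2\times\SL(2,\R)/\Gamma$ is Bernoulli for $b=0$ and for no other value of $b$.

We also show that the horocycle flow is the only exception of this kind.

{\it For a centered walk and an unbounded one-parameter subgroup of a simple Lie group acting on $G/\Gamma$, if the flow is not a horocycle flow, then $F$ is not loosely Bernoulli} (Theorem \ref{other} and Corollary \ref{classif}).

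The main point is the Bernoulli property. As in Ratner's work \cite{Ra1}, two horocycle arcs of length $\sqrt M$ have pieces of length $\eta\sqrt M$ which stay close after a change of parameter of slope $1+O(\eta)$. Two walks cannot follow such a change of parameter at all times, since they have the same variance. We show that they can follow it at most times, with a loss $O(\eta)$ at each dyadic scale. This allows $\eta$ of order $1/\log M$, and so a proportion $1/\log M$ of a time interval of length $M$ is matched. The rest is used again at the scale $M/\log^2M$. The successive gains add up like $\int dy/(y\log y)$, with $y=\log M$, and this integral diverges.

Section \ref{prelim} describes the walks and gives a criterion for the Bernoulli property. The coupling is constructed for Brownian motions in Section \ref{brown}. Section \ref{approx} compares the walk with a Brownian motion, and the Bernoulli property is proved in Section \ref{bern}. The negative results are in Section \ref{neg}.

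\section{\bf Walks, sceneries and couplings}\label{prelim}

\subsection{\bf The walk}\label{walk}

\

Throughout, $(\Omega,\theta)$ is a two-sided mixing subshift of finite type, $\PP$ is the Gibbs measure of a H\"older potential, and $\zeta:\Omega\to\R$ is a H\"older function which is not cohomologous to a constant. The {\it drift} is $\bar\zeta=\int\zeta\,d\PP$. This includes nondegenerate random walks with finitely many possible steps. By Markov partitions, it also includes H\"older cocycles over transitive Anosov diffeomorphisms \cite{Bow}.

Cohomologous functions $\zeta$ give isomorphic maps $F$. So we may assume that $\zeta$ depends only on $(\omega_k)_{k\le0}$ \cite{Bow}. Then $Z_t$ is a function of $\omega_{<t}=(\omega_k)_{k<t}$. We call $p=\omega_{<0}$ the {\it past}, and write $\PP_p$ for the continuous version of the conditional law of the future $(\omega_k)_{k\ge0}$.

We recall three classical consequences of the theory of transfer operators (\cite{Bow}, \cite{GH}). They are stated for a centered walk. Its asymptotic variance is positive and is normalised to be $1$. All estimates are uniform in the pasts, and $0<\vartheta<1$.

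{\bf (W1)} If $p,p'$ end with the same $r\ge1$ symbols, the total variation distance between $\PP_p$ and $\PP_{p'}$ is at most $C\vartheta^r$. If they are followed by the same future, the two walks satisfy $|Z_t-Z'_t|\le C\vartheta^r$ for all $t\ge0$.

{\bf (W2)} We have $\E_pZ_n^2=n+O(1)$ and, for $|\tau|\le\tau_0$ with $\tau_0>0$ small,
$$\E_pe^{i\tau Z_n}=e^{-n\tau^2/2+O(n|\tau|^3)}(1+O(|\tau|))+O(\vartheta^n).$$

In the {\it lattice case}, $\zeta$ is cohomologous to a function with values in a coset of a group $\Lambda=q\Z$. We take $q$ maximal and replace $\zeta$ by this function, which can again be chosen to depend only on $(\omega_k)_{k\le0}$. In the other case we put $\Lambda=\R$ and $q=1$. In both cases, two trajectories satisfy $Z'_t-Z_t\in\Lambda$.

The local limit theorem says the following. For an admissible word $\mathbf w$ and a bounded interval $J$, the $\PP_p$-probability that $\omega_{<n}$ ends with $\mathbf w$ and $Z_n\in v+J$ is equivalent to $\PP[\mathbf w]\,|J|/\sqrt{2\pi n}$, uniformly for bounded $v$. In the lattice case, $v+J$ is replaced by a point of the coset containing $Z_n$, and $|J|$ by $q$. Hence:

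{\bf (W3)} For all $r,A,\delta>0$ there are $L\ge r$ and $c_1>0$ with the following property. For all $p,p'$ and $e\in\Lambda$ with $|e|\le A$, there are two words of length $L$, of probability at least $c_1$ under $\PP_p$ and $\PP_{p'}$ respectively, which end with the same $r$ symbols and give $|Z'_L-Z_L-e|\le\delta$.

\subsection{\bf A criterion for the Bernoulli property}

\

The scenery is $E=G/\Gamma$, where $\Gamma$ is a lattice in a connected Lie group $G$ and $\mu$ is the Haar probability measure. The flow is left translation by a one-parameter subgroup $(g_t)$. We use a right invariant Riemannian metric with $\dist(g_t,\Id)\le|t|$, and the induced metric on $E$.

Put $x_t=g_{Z_t}x$. The {\it state} at time $t$ is $\sigma_t=((\theta^t\omega)_{<0},x_t)$. The states form a stationary Markov chain, whose stationary law is denoted by $\lambda$. Objects attached to a second trajectory carry a prime.

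Fix $\delta>0$. A time $t$ is a {\it mismatch} if $\omega_t\ne\omega'_t$ or $\dist(x_{t+1},x'_{t+1})>4\delta$. For states $\sigma=(p,x)$ and $\sigma'=(p',x')$, let $d_n(\sigma,\sigma')$ be the minimum, over the couplings of $\PP_p$ and $\PP_{p'}$, of the expected proportion of mismatches in $[0,n)$.

Let $\rho(\delta)$ be the infimum of the numbers $r$ such that, for every $\eps>0$, there are $n\ge1$ and a set $\cG$ of states with
$$\lambda(\cG)>1-\eps\quad\text{and}\quad d_n\le r\ \text{ on }\cG\times\cG.$$

\begin{lem}\label{crit}
If $\rho(\delta)=0$ for all small $\delta$, then $F$ is Bernoulli.
\end{lem}
\begin{proof}
Let $Q$ be a finite partition of $E$ with $\mu(\partial Q)=0$, and put
\begin{equation}\label{defP}
P_t=(\omega_t,Q(x_{t+1})).
\end{equation}
If $t$ is not a mismatch, then $P_t=P'_t$, unless $x_{t+1}$ is within $4\delta$ of $\partial Q$. Take $\sigma,\sigma'$ independent with law $\lambda$. For suitable $\delta$ and $n$, the mean $\bar d$-distance between the laws of $(P_t)_{0\le t<n}$ given $\sigma$ and given $\sigma'$ is then arbitrarily small.

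Since $(P_t)_{t<0}$ is a function of $\sigma_0$, convexity of $\bar d$ shows that $(P_t)$ is very weak Bernoulli. By Ornstein's theory \cite{Or}, such a process is Bernoulli, and an increasing limit of Bernoulli factors is Bernoulli. We conclude with an increasing sequence of partitions $Q$ separating points.
\end{proof}

\section{\bf Brownian motions along two horocycles}\label{brown}

In Sections \ref{brown} to \ref{bern}, $G=\SL(2,\R)$ and $g_t=u_t$, where
$$u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad v_c=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad a_s=\begin{pmatrix}s^{1/2}&0\\0&s^{-1/2}\end{pmatrix}.$$
We have $a_su_ta_s^{-1}=u_{st}$ and $a_sv_ca_s^{-1}=v_{c/s}$. By the first relation, normalising the variance of the walk does not change the isomorphism class of $F$.

In this section we fix $0<\delta<q/2$, a neighbourhood $\cO$ of $\Id$ and a power of two $K$. We put $\varpi=\delta/q$. Given $x,x'\in E$ and two paths $W,W'$, we say that a time $t$ is {\it good} if
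$$u_{W'_t}x'\in\cO\,u_{W_t}x\quad\text{and}\quad\dist(W'_t-W_t,\,q\Z)\le\delta.$$

\begin{prop}\label{BM}
Let $\eps>0$. For every large enough power of two $m$, there is $E_m\subset E$ with $\mu(E_m)>1-\eps$ and the following property. For all $x,x'\in E_m$, two standard Brownian motions $W,W'$ can be coupled so that the expected proportion of good times in $K\Z\cap[0,m)$ is at least $\varpi/4$.
\end{prop}

It is essential that the bound $\varpi/4$ does not depend on $\cO$, $K$ or $\eps$. Only the values of $W,W'$ at integer times are used. We write $\Pr$ for the probability under a coupling.

\subsection{\bf Pieces of orbits which stay close}

\begin{lem}\label{vertex}
For every compact set $\cC\subset E$ there is $B\ge1$ such that, for $s>0$ and $x,x'\in a_s\cC$, there are $\alpha,\alpha',c$ with
\begin{equation}\label{vert}
u_{\alpha'}x'=v_c\,u_\alpha x,
\end{equation}
$|\alpha|,|\alpha'|\le Bs$ and $(Bs)^{-1}\le|c|\le B/s$.
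\end{lem}
\begin{proof}
Conjugating by $a_s$, we may take $s=1$. A lattice is not contained in the upper triangular group, so we can write $x'=hx$ with $c:=h_{21}\ne0$. Put $\alpha'=(1-h_{11})/c$ and $\alpha=(h_{22}-1)/c$. Then $u_{\alpha'}hu_{-\alpha}=v_c$. Near a given pair $(x,x')$ the matrix $h$ can be chosen continuously. Compactness gives the bounds, and a measurable choice.
\end{proof}

As in \cite{Ra1}, we use the identity
\begin{equation}\label{mob}
u_{\psi(w)}\,v_c\,u_{-w}=\begin{pmatrix}(1-cw)^{-1}&0\\c&1-cw\end{pmatrix},\qquad\text{for }\psi(w)=\frac w{1-cw}.
\end{equation}
This matrix is close to $\Id$ when $c$ and $cw$ are small.

\subsection{\bf Brownian bridges along a curve}

\

The next lemma uses the dyadic scheme of \cite{KMT}, with maximal couplings in place of quantile couplings.

\begin{lem}\label{follow}
Let $N\ge4$ be a power of two. Let $\psi:\R\to\R$ be Lipschitz with $|\psi'-1|\le\eta\le1/2$ a.e. Let $W,W'$ be Brownian bridges on $[0,N]$ whose prescribed end values satisfy
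$$|W_N-W_0|\le2\sqrt N,\qquad|W'_t-\psi(W_t)|\le\eta\sqrt N\ \text{ for }t=0,N.$$
They can be coupled so that $\Pr(W'_t\ne\psi(W_t))\le C_0\,\eta\log N$ for every integer $t\in[N/4,3N/4]$, with an absolute constant $C_0$.
\end{lem}
\begin{proof}
1) If $X$ has law $\mathsf N(v,s^2)$, the law of $\psi(X)$ is within $C\eta$ of $\mathsf N(\psi(v),s^2)$ in total variation. Indeed, we may assume $v=\psi(v)=0$ and $s=1$. Then $|\psi(y)-y|\le\eta|y|$. For the standard Gaussian density $\varphi$, this gives $\int|\varphi(y)-\varphi(\psi(y))\psi'(y)|\,dy\le C\eta$.

2) We draw the values at the midpoints of the dyadic intervals, from the longest to the shortest. Given the values at the ends of $I=[t_1,t_2]$, the value at the midpoint has law $\mathsf N(\frac12(W_{t_1}+W_{t_2}),|I|/4)$, and likewise for $W'$. We couple the midpoint values of $\psi(W)$ and $W'$ maximally, and speak of a failure if they differ. By 1), the conditional probability of a failure is at most
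\begin{equation}\label{fail}
C\eta+\frac C{\sqrt{|I|}}\Bigl(\eta\,|W_{t_2}-W_{t_1}|+\sum_{i=1,2}|W'_{t_i}-\psi(W_{t_i})|\Bigr).
\end{equation}

3) Let $I_0\supset I_1\supset\cdots$ be the dyadic intervals with $t$ in their interior. There are at most $\log_2N$ of them, and $t$ is the midpoint of the last one. Suppose that no failure occurred for $I_0,\dots,I_{j-1}$. Then the sum in (\ref{fail}) for $I_j$ vanishes, unless $I_j$ contains $0$ or $N$. In that case $|I_j|\ge N/2$, and the sum is at most $2\eta\sqrt N$. Moreover $\E|W_{t_2}-W_{t_1}|\le3\sqrt{|I_j|}$. So the first failure occurs at $I_j$ with probability at most $C\eta$.
\end{proof}

Put $\eps_1=\varpi/(20C_0)$. Consider a dyadic time interval of length $N$ at whose ends the values of $W,W'$ are given. We call it {\it captured} if (\ref{vert}) holds for some $\alpha,\alpha',c$ such that
$$N^{-2/3}\le|c|\le\frac{\eps_1}{\sqrt N\log N},\qquad W-\alpha=W'-\alpha'\in[-\sqrt N,\sqrt N]\ \text{ at both ends.}$$

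\begin{lem}\label{captured}
If $N$ is large enough, the two bridges on a captured interval can be coupled so that each integer time in the middle half of the interval is good with probability at least $\varpi$.
\end{lem}
\begin{proof}
Define $\psi$ by (\ref{mob}) for $|w|\le2\sqrt N$, and extend it with slope $1$. Lemma \ref{follow} applies to $W-\alpha$ and $W'-\alpha'$ with $\eta=5\eps_1/\log N$. Let $t$ be in the middle half and put $w=W_t-\alpha$. Outside an event of probability $\varpi/4$, we have $W'_t-\alpha'=\psi(w)$. If this holds and $|w|\le2\sqrt N$, then
$$u_{W'_t}x'=(u_{\psi(w)}v_cu_{-w})\,u_{W_t}x\in\cO\,u_{W_t}x,\qquad W'_t-W_t=\alpha'-\alpha+\psi(w)-w.$$

The variable $y=w/\sqrt N$ is Gaussian, with mean in $[-1,1]$ and variance in $[3/16,1/4]$. So $\Pr(|y|\le2)\ge3/4$. On $[-2,2]$, the function $\chi(y)=\psi(\sqrt Ny)-\sqrt Ny$ satisfies $|\chi''|\ge|c|N\ge N^{1/3}$. By van der Corput's lemma,
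$$\E\bigl[1_{|y|\le2}\,e^{2\pi ij\chi(y)/q}\bigr]=O(N^{-1/6})\quad\text{for each integer }j\ne0,$$
uniformly in the data. Hence, given $|y|\le2$, the variable $\chi(y)$ is asymptotically uniform modulo $q$. The time $t$ is therefore good with probability at least $\frac34\cdot2\varpi-\frac14\varpi-o(1)$.
\end{proof}

\subsection{\bf Capture at successive scales}

\

Fix a compact set $\cC\subset E$ and $D>0$ with $\mu(E\setminus\cC)+D^{-2}<\eps/8$. Let $B$ be given by Lemma \ref{vertex}. A dyadic interval $[t,t+M]$ is {\it regular} for $(W,x)$ if
$$|W_{t+M}-W_t|\le D\sqrt M\quad\text{and}\quad u_{W_t}x\in a_{\sqrt M}\,\cC.$$
Let $N(M)$ be the largest power of two not exceeding $\eps_1^2M/(B\log M)^2$.

\begin{lem}\label{capture}
There is $c_2>0$ such that the following holds for large $M$. On an interval of length $M$ which is regular for $(W,x)$ and for $(W',x')$, the values of the two bridges at the multiples of $N=N(M)$ can be coupled so that the expected proportion of captured subintervals of length $N$ is at least $c_2/\log M$.
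\end{lem}
\begin{proof}
Changing origins, we may assume that the interval is $[0,M]$ and $W_0=W'_0=0$. Take $\alpha,\alpha',c$ from Lemma \ref{vertex} with $s=\sqrt M$. By the choice of $N$, the number $c$ satisfies the bounds required for a captured interval.

On the square $[-\sqrt M,\sqrt M]^2$, the density of $(W_{M/4}-\alpha,W_{3M/4}-\alpha)$ is at least $c_3/M$, with $c_3=c_3(B,D)>0$. The same is true for $W'-\alpha'$. So we can arrange that, on an event of probability $4c_3$, both pairs are equal to the same uniform point of the square. On this event we use the same bridge for $W-\alpha$ and $W'-\alpha'$ on $[M/4,3M/4]$. All other values are drawn independently from their conditional laws.

Let $[t,t+N]\subset[M/3,2M/3]$. On the above event, $|W_t-\alpha|\le\sqrt N$ has probability at least a constant times $\sqrt{N/M}$. Given this, $|W_{t+N}-\alpha|\le\sqrt N$ has probability bounded below. Finally $\sqrt{N/M}\ge\eps_1/(2B\log M)$.
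\end{proof}

\begin{proof}[Proof of Proposition \ref{BM}]
1) {\it The scales.} Fix $M_*$ so large that, for $M\ge M_*$, Lemma \ref{capture} applies to $M$, Lemma \ref{captured} applies to $N(M)$, and $N(M)\ge4K$. Put $M_0=m$ and $M_{i+1}=N(M_i)$. Let $S$ be the first index with $M_S<M_*$. If $M_*$ is large, then $\log M_i-\log M_{i+1}\le3\log\log M_i$ for $i<S$, and so
\begin{equation}\label{diverge}
\Sigma:=\sum_{i<S}\frac1{\log M_i}\ \ge\ \frac14\int_{\log M_*}^{\log m}\frac{dy}{y\log y}\ \underset{m\to\infty}\longrightarrow\ \infty.
\end{equation}

2) {\it The coupling.} Draw $W_m,W'_m$ independently and declare $[0,m]$ free. At stage $i<S$, the free intervals have length $M_i$, and no value has been drawn in their interiors. In each of them we draw the values at the multiples of $M_{i+1}$. We use Lemma \ref{capture} if the interval is regular for both paths, and independent bridges otherwise. The captured subintervals are filled by Lemma \ref{captured}. The others are the free intervals of the next stage. At the end, the remaining free intervals are filled independently.

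At each step, given all previous draws, the new values of each path have the law of a Brownian bridge. So $W$ and $W'$ are Brownian motions.

3) {\it The free proportion.} Let $f_i$ be the expected proportion of $[0,m]$ covered by free intervals at stage $i$. Let $b_i(x)$ be the expected proportion, among all dyadic intervals of length $M_i$ in $[0,m]$, of those which are not regular for $(W,x)$. It does not depend on the coupling, and $\int b_i\,d\mu<\eps/8$. By Lemma \ref{capture},
$$f_i-f_{i+1}\ge\frac{c_2}{\log M_i}\bigl(f_S-b_i(x)-b_i(x')\bigr).$$
Put $\bar b=\Sigma^{-1}\sum_{i<S}b_i/\log M_i$. Summing over $i$ gives
$$f_S\le\bar b(x)+\bar b(x')+(c_2\Sigma)^{-1}.$$
The set $E_m=\{\bar b\le1/8\}$ has measure greater than $1-\eps$. By (\ref{diverge}), $f_S\le1/2$ for $x,x'\in E_m$ and $m$ large. So captured intervals cover at least half of $[0,m]$ on average, and Lemma \ref{captured} gives the bound $\varpi/4$.
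\end{proof}

\section{\bf Comparison of the walk with a Brownian motion}\label{approx}

In this section the walk is centered, with variance $1$. We work under $\PP_p$, and all bounds are uniform in $p$. We write $\Ent$ for differential entropy and $\mathrm I$ for mutual information.

Let $\xi_1,\xi_2,\dots$ be i.i.d. and independent of the walk. We take for their density an even Schwartz function whose Fourier transform is supported in $[-\tau_0,\tau_0]$. Put $\xi_0=0$ and
$$Y_t=Z_t+\xi_t.$$

\begin{lem}\label{ent}
We have $\Ent(Y_n)\ge\frac12\log(2\pi en)-Cn^{-1/3}$. Moreover, for $R\ge1$, $\PP_p(|Z_n|\le R)\le CR/\sqrt n$.
\end{lem}
\begin{proof}
By (W2) and Fourier inversion, the density $f$ of $Y_n/\sqrt n$ satisfies $\|f-\varphi\|_\infty\le\epsilon:=Cn^{-1/2}$. This gives the second assertion. For large $n$ we have $\varphi+\epsilon<1$, hence
$$\int f\log\frac1f\ \ge\ \int(\varphi-\epsilon)^+\log\frac1{\varphi+\epsilon}\ \ge\ \frac12\log(2\pi e)-C\epsilon\log^2\frac1\epsilon.$$
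For bounded $n$ it suffices to use $\Ent(Y_n)\ge\Ent(\xi_1)>-\infty$.
\end{proof}

Let $K\le m$ be powers of two and write $\mathbf Y=(Y_K,Y_{2K},\dots,Y_m)$. The next lemma applies Marton's coupling argument \cite{Ma} at each dyadic level.

\begin{lem}\label{transfer}
The vector $\mathbf Y$ can be coupled with a Brownian motion $W$ so that the expected proportion of times $t\in K\Z\cap[0,m)$ with $Y_t\ne W_t$ is at most $CK^{-1/6}$.
\end{lem}
\begin{proof}
Let $l\in[K,m]$ be a power of two. Let $H_l$ be the relative entropy of the law of $(Y_{jl})_{1\le j\le m/l}$ with respect to that of $(W_{jl})_{1\le j\le m/l}$. Since conditioning reduces entropy, (W2) and Lemma \ref{ent} give
$$H_l\le\sum_{j<m/l}\Bigl(\frac12\log(2\pi l)+\frac{\E(Y_{jl+l}-Y_{jl})^2}{2l}-\Ent(Y_{jl+l}\mid\omega_{<jl})\Bigr)\le C\,\frac ml\,l^{-1/3}.$$

We draw first the values at time $m$. Then, for $l=m/2,m/4,\dots,K$, we draw the values at the odd multiples of $l$, from left to right. Each time, we couple maximally the conditional laws of $Y_t$ and of $W_t$, given the earlier values of the respective process.

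For an odd multiple $t$ of $l$, let $e_t$ be the total variation distance between this conditional law of $Y_t$ and $\mathsf N(\frac12(Y_{t-l}+Y_{t+l}),l/2)$. The chain rule and Pinsker's inequality give $\sum_t2\,\E e_t^2\le H_l$. So the average of $\E e_t$ over this level is at most $Cl^{-1/6}$. Likewise $\Pr(Y_m\ne W_m)\le Cm^{-1/6}$.

If the processes agree at $t\pm l$, they disagree at $t$ with conditional probability $e_t$. As in Lemma \ref{follow}, a disagreement at a given time requires a first failure, either at $m$ or at the midpoint of a dyadic interval having this time in its interior. The expected proportion is thus at most $\sum_{l\ge K}Cl^{-1/6}$, the sum being over powers of two.
\end{proof}

We will also need to know that conditioning on $\mathbf Y$ has little effect on short pieces of the walk. For an interval $I=[t,t')$, write $\omega_I=(\omega_k)_{k\in I}$. Let $\Delta_I$ be the total variation distance between the law of $\omega_I$ given $(\omega_{<t},\mathbf Y)$ and its law given $\omega_{<t}$.

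\begin{lem}\label{cond}
Let $J\ge2$ be a power of two. For $K$ large enough, and uniformly in $m$:

a) the average of $\E\Delta_I$ over the intervals $I=[t,t+K/J)$, $t\in K\Z\cap[0,m)$, is at most $J^{-1/2}$;

b) for any family of disjoint intervals $I\subset[0,m)$ of length $n$, we have $\sum_In\,\E\Delta_I\le m\,(n\log K/K)^{1/2}$.
\end{lem}
\begin{proof}
By Pinsker's inequality, $2(\E\Delta_I)^2\le\mathrm I(\omega_I;\mathbf Y\mid\omega_{<t})$. Bounding the entropy of each increment by its second moment, we get
\begin{equation}\label{entY}
\Ent(\mathbf Y)\le\frac m{2K}\log\bigl(2\pi e(K+C)\bigr).
\end{equation}

b) By the chain rule, the sum of the informations is at most
$$\mathrm I(\omega_{[0,m)};\mathbf Y)=\Ent(\mathbf Y)-\frac mK\Ent(\xi_1)\le\frac mK\log K.$$
There are at most $m/n$ intervals, and we apply the Cauchy-Schwarz inequality.

a) Let $\mathbf Y_{>t}$ be the part of $\mathbf Y$ after time $t$. Put $S_t=\Ent(\mathbf Y_{>t}\mid\omega_{<t})$ and $S_m=0$. Given $\omega_{<t}$, the other coordinates of $\mathbf Y$ are independent of $(\omega_I,\mathbf Y_{>t})$. Therefore
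\begin{align*}
\mathrm I(\omega_I;\mathbf Y\mid\omega_{<t})&=S_t-\Ent(\mathbf Y_{>t}\mid\omega_{<t+K/J})\\
&\le S_t-S_{t+K}-\Ent(Y_{t+K}\mid\omega_{<t+K/J}).
\end{align*}
The differences $S_t-S_{t+K}$ add up to $\Ent(\mathbf Y)$. By (\ref{entY}) and Lemma \ref{ent}, the average information is at most $\frac12\log\frac J{J-1}+O(K^{-1/3})\le2/J$.
\end{proof}

\section{\bf Centered walks in a horocyclic scenery}\label{bern}

\begin{thm}\label{main}
Let $\Gamma$ be a lattice in $\SL(2,\R)$ and let $(g_t)$ be the horocycle flow on $\SL(2,\R)/\Gamma$. For every centered walk as in Subsection \ref{walk}, the map $F$ is isomorphic to a Bernoulli shift.
\end{thm}

We match a fixed proportion of the time and use the best available coupling on the rest. This way of improving a matching comes from the theory of isometric extensions (\cite{Ru1}, \cite{ORW}).

\begin{proof}
By Lemma \ref{crit}, it suffices to get a contradiction from $\rho:=\rho(\delta)>0$, with $0<\delta<q/2$.

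1) {\it Choice of the constants.} Take $A$ with $\Pr(|\xi_1|>A)\le\varpi/32$. Take $r$ such that $C\vartheta^r\le\min(\delta,\rho/2)$ in (W1). Let $L,c_1$ be given by (W3) for $r$, $2A+q$ and $\delta$. Put $\gamma=c_1\rho\varpi/32$, and take a power of two $J\ge2$ with $2J^{-1/2}\le\gamma$.

Now let $\eps>0$. The numbers $\gamma$ and $J$ do not depend on it. Choose $n$ and $\cG$ with $\lambda(\cG)>1-\eps$ and $d_n\le\rho+\eps$ on $\cG\times\cG$. Choose a power of two $K$, and put $N=K/J$. We take $K$ so large that Lemma \ref{cond} applies, the bound in Lemma \ref{transfer} is at most $\varpi/32$, and
$$(L+n)/N\le\eps,\qquad n\log K/K\le\eps^2.$$
Choose $\cO$ such that $\dist(u_whu_{-w},\Id)\le\delta$ for $h\in\cO$ and $|w|\le N\|\zeta\|_\infty+A$. Finally take $m$ and $E_m$ from Proposition \ref{BM}.

2) {\it Aligned states.} Two states $\sigma=(p,x)$ and $\sigma'=(p',x')$ are called {\it aligned} if there is $e\in\Lambda$, with $|e|\le2A+q$, such that
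$$\dist(u_{w+e}x',u_wx)\le2\delta\quad\text{for all }|w|\le N\|\zeta\|_\infty.$$
We claim that there is a function $b_0\ge0$, with $\int b_0\,d\lambda\le\eps$, such that for all $\sigma,\sigma'$
\begin{equation}\label{head}
d_N(\sigma,\sigma')\le\rho+2\eps+b_0(\sigma)+b_0(\sigma')-\tfrac12c_1\rho\,1_{\sigma,\sigma'\text{ aligned}}.
\end{equation}

If the states are aligned, we couple the first $L$ symbols so that the two words of (W3) occur together with probability at least $c_1$. On this event, by (W1), the later symbols can be made to coincide with probability at least $1-\rho/2$. When they do, $|Z'_t-Z_t-e|\le2\delta$ for $t\ge L$, and there is no mismatch in $[L,N)$.

If the two words do not occur together, or if the states are not aligned, we use the optimal couplings for $d_n$ on successive intervals of length $n$, starting at time $L$. Let $b_0(\sigma)$ be the expected proportion of the starting times $L,L+n,\dots$ of these intervals at which the chain issued from $\sigma$ is outside $\cG$. By stationarity $\int b_0\,d\lambda\le\eps$, and (\ref{head}) follows.

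3) {\it Coupling on $[0,m)$.} Let $\sigma=(p,x)$ and $\sigma'=(p',x')$ with $x,x'\in E_m$. We glue the coupling of $(W,W')$ from Proposition \ref{BM} with the couplings of $(\mathbf Y,W)$ and $(\mathbf Y',W')$ from Lemma \ref{transfer}.

Cut each interval $[jK,jK+K)$ into a {\it head} of length $N$, then intervals of length $n$, then a remainder shorter than $n$. We draw the symbols on these intervals $I=[t,t')$ from left to right. We couple the law of $\omega_I$ given $(\omega_{<t},\mathbf Y)$ with the law of $\omega'_I$ given $(\omega'_{<t},\mathbf Y')$, so as to minimise the expected number of mismatches. Then $(\omega,\mathbf Y)$ and $(\omega',\mathbf Y')$ have their correct laws. By the definition of $\Delta_I$,
\begin{equation}\label{fill}
d_m(\sigma,\sigma')\le\sum_I\frac{|I|}m\ \E\bigl[d_{|I|}(\sigma_t,\sigma'_t)+\Delta_I+\Delta'_I\bigr].
\end{equation}

4) {\it Many heads start from aligned states.} Suppose that $t\in K\Z$ is good, that $Y_t=W_t$ and $Y'_t=W'_t$, and that $|\xi_t|,|\xi'_t|\le A$. The expected proportion of such times is at least $\varpi/4-4\varpi/32=\varpi/8$. At such a time $u_{\xi'_t}x'_t=hu_{\xi_t}x_t$ with $h\in\cO$. Hence
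$$u_{w+\xi'_t-\xi_t}\,x'_t=(u_{w-\xi_t}\,h\,u_{\xi_t-w})\,u_wx_t.$$
Moreover $\xi'_t-\xi_t=(W'_t-W_t)-(Z'_t-Z_t)$ is within $\delta$ of some $e\in\Lambda$. By the choice of $\cO$, the states $\sigma_t,\sigma'_t$ are aligned.

5) {\it Conclusion.} In (\ref{fill}) we use (\ref{head}) on the heads, whose total weight is $1/J$. On the intervals of length $n$ we use
$$d_n(\sigma_t,\sigma'_t)\le\rho+\eps+1_{\sigma_t\notin\cG}+1_{\sigma'_t\notin\cG}.$$
The remainders have total weight at most $\eps$. With Lemma \ref{cond} and step 4), we get
\begin{align*}
d_m(\sigma,\sigma')&\le\rho+7\eps+b(\sigma)+b(\sigma')-\frac1J\Bigl(\frac{c_1\rho}2\cdot\frac\varpi8-2J^{-1/2}\Bigr)\\
&\le\rho+7\eps+b(\sigma)+b(\sigma')-\gamma/J.
\end{align*}
Here $b(\sigma)$ is a weighted average of expectations of $b_0(\sigma_t)$ and $1_{\sigma_t\notin\cG}$, for the chain issued from $\sigma$. It does not depend on the coupling, and $\int b\,d\lambda\le\eps$.

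The set of states with $x\in E_m$ and $b(\sigma)\le\sqrt\eps$ has measure at least $1-\eps-\sqrt\eps$. For $\eps$ small, $d_m\le\rho-\gamma/(2J)$ on all pairs of such states. Since $\eps$ is arbitrarily small, this contradicts the definition of $\rho$.
\end{proof}

\section{\bf Other homogeneous sceneries and walks with a drift}\label{neg}

The two proofs below use an induction on scales in the manner of Kalikow \cite{Kal}. Their geometric input is polynomial divergence, in the form used by Ratner \cite{Ra2} and by Kanigowski, Vinhage and Wei \cite{KVW} to study the Kakutani class of unipotent flows. For positive $\zeta$ and unipotent flows, Theorem \ref{other} can be deduced from \cite{Kat} and \cite{KVW}.

\subsection{\bf Matching of two trajectories}

\

Recall that in a loosely Bernoulli system every finite-valued process has the following property (\cite{Fe}, \cite{ORW}). For two independent pasts, the mean $\bar f$-distance between the conditional laws of the next $n$ symbols tends to $0$ as $n\to\infty$. In a Bernoulli system the same holds for $\bar d$ \cite{Or}.

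\begin{lem}\label{match}
Suppose that the flow has zero entropy and that $F$ is loosely Bernoulli. Let $\cO$ be a neighbourhood of $\Id$. For large $n$ there is a coupling of two stationary trajectories, with $x,x'$ independent, and a random set $\cM$ of pairs $(t,t')\in[0,n)^2$, strictly increasing in both coordinates, such that
$$\E\,\#\cM\ge3n/4\qquad\text{and}\qquad x'_{t'}\in\cO x_t\ \text{ for }(t,t')\in\cM.$$
If $F$ is Bernoulli, we can take $t'=t$ in all pairs.
\end{lem}
\begin{proof}
Choose a finite partition $Q$ in which, apart from one atom of measure less than $1/10$, any two points $y,y'$ of an atom satisfy $y'\in\cO y$. Define $P_t$ by (\ref{defP}). The Abramov-Rokhlin formula \cite{AR} gives $h(F)=h(\theta)$. So the Shannon entropies satisfy
$$H(P_{[0,n)}\mid P_{<0})\le nh(\theta)=H(\omega_{[0,n)}\mid\sigma_0)\le H(P_{[0,n)}\mid\sigma_0).$$
As $P_{<0}$ is a function of $\sigma_0$, the conditional laws of $P_{[0,n)}$ given $P_{<0}$ and given $\sigma_0$ coincide. Take independent initial states and an optimal coupling of these laws. Take an optimal matching of the two names, and remove the pairs falling in the exceptional atom.
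\end{proof}

\subsection{\bf Flows of zero entropy on other simple groups}

\begin{thm}\label{other}
Let $G$ be a connected noncompact simple Lie group with trivial centre, not isomorphic to $\PSL(2,\R)$, and let $\Gamma$ be a lattice. Let $(g_t)$ be an unbounded one-parameter subgroup such that all eigenvalues of $\Ad g_1$ have modulus $1$. For every walk as in Subsection \ref{walk}, with any drift, $F$ is not loosely Bernoulli.
\end{thm}
\begin{proof}
We identify $G$ with $\Ad G\subset\mathrm{End}(\fg)$. We use a small exponent $\kappa>0$, a much smaller exponent $\beta>0$, and a large scale $\ell$. The constants $C$ in the exponents do not depend on $\kappa$ or $\beta$.

1) {\it Coordinates.} Write $g_t=u_te_t$, where $u_t=\exp tU$ is unipotent, $U\ne0$, and $(e_t)$ is bounded and commutes with $(u_t)$. We use an $(e_t)$-invariant norm on $\fg$. Apply the Jacobson-Morozov theorem in the centraliser of $(e_t)$, which is reductive. It gives a subalgebra $\fh\simeq\mathfrak{sl}(2,\R)$ containing $U$ and fixed pointwise by $(e_t)$. The image of $a_s$ in $G$ is again denoted by $a_s$.

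Let $\cN$ be the normaliser of $\fh$. Its Lie algebra is the sum of $\fh$ and of the centraliser of $\fh$. Let $\fr$ be the orthogonal complement of this sum for the Killing form. Then $\fr$ is $\cN$-invariant and has no nonzero vector annihilated by $\fh$. Since $\fh$ is not an ideal, $\fr\ne0$.

Choose $\delta_0\in(0,1/2]$ such that $(k,R)\mapsto k\exp R$ is injective on $\cN\times\{R\in\fr:|R|\le\delta_0\}$. Let $\mathcal V$ be a small compact neighbourhood of $\Id$ in $\cN$. Each $k\in\mathcal V$ is the product of a bounded element centralising $\fh$ and of the image of a matrix $(k_{ij})\in\SL(2,\R)$ whose entries are within $1/2$ of those of $\Id$. Define the neighbourhood of $\Id$
$$\cK(\ell)=\bigl\{k\exp R:\ k\in\mathcal V,\ |k_{21}|\le\ell^{-1},\ R\in\fr,\ |R|\le\delta_0,\ \sup_{|w|\le\ell}|\Ad(u_w)R|\le1\bigr\}.$$

Write $\tilde g=a_\ell^{-1}ga_\ell$ and $\tilde R=\Ad(a_\ell^{-1})R$. For $k\exp R\in\cK(\ell)$, the element $\tilde k$ is bounded. In an irreducible component of $\fr$ of highest weight $\nu\ge1$, the coordinate of $R$ of weight $\nu-2j$ is $O(\ell^{-j})$. Conjugation multiplies it by $\ell^{j-\nu/2}$, so $|\tilde R|=O(\ell^{-1/2})$. Also $\tilde g_w=u_{w/\ell}\,e_w$. Hence, for $h=k\exp R\in\cK(\ell)$ and $|w|,|w'|\le\ell^{1+2\kappa}$,
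\begin{equation}\label{resc}
\tilde g_{w'}\tilde h\tilde g_{-w}=k^*\exp R^*,\qquad\|k^*\|\le\ell^{C\kappa},\quad|R^*|\le\ell^{C\kappa-1/2},
\end{equation}
where $k^*=\tilde g_{w'}\tilde k\tilde g_{-w}\in\cN$ and $R^*=\Ad(\tilde g_w)\tilde R\in\fr$. It follows that, for $h_1,h_2\in\cK(\ell)$, the element $\tilde h_2^{-1}\tilde g_{w'}\tilde h_1\tilde g_{-w}$ has norm at most $\ell^{C_1\kappa}$ and is within $\ell^{-1/3}$ of $\cN$ in norm.

2) {\it An exceptional set.} Let $\cE_\ell$ be the set of $y\in E$ fixed by some element, other than $\Id$, with these last two properties. We show that $\mu(\cE_\ell)\le\ell^{-c}$ for some $c>0$.

For $T\in\mathrm{End}(\fg)$ and $g\in G$, let $\Phi_T(g):\fh\to\fg/\fh$ be the map induced by $gTg^{-1}$. Suppose that $\Phi_T\equiv0$. Then $T$ preserves all conjugates of $\fh$. Let $R\in\fr$ be a highest weight vector. The conjugates $\Ad(\exp tR)\fh$, $t\in\R$, all contain $U$. Any $X$ in their intersection satisfies $[R,X]\in\fh\cap\fr=0$, so $X\in\R U$. Thus $U$, and in the same way each of its conjugates, is an eigenvector of $T$. These vectors form a connected set which spans $\fg$. So $T$ is scalar.

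The maps $\Phi_T$ form a finite dimensional space of analytic maps. Fix a compact neighbourhood $\cD$ of $\Id$. The sublevel estimate for such spaces \cite[Section 3]{KM1} gives $c_4>0$ with
\begin{equation}\label{sublevel}
\mathrm{Haar}\{g\in\cD:\ |\Phi_T(g)|<\epsilon\,\dist(T,\R\Id)\}=O(\epsilon^{c_4}),\quad\text{uniformly in }T.
\end{equation}

The complement in $E$ of $\{g\Gamma:\|g\|\le r\}$ has measure $O(r^{-c_5})$ for some $c_5>0$ \cite[Section 5]{KM2}. So we may restrict to the points $y=gg_0\Gamma$, where $g\in\cD$ and $g_0$ is one of at most $\ell^{C\kappa}$ elements of norm at most $\ell^\kappa$. If such a point is in $\cE_\ell$, then $|\Phi_T(g)|=O(\ell^{-1/3})$ for some $T=g_0\gamma g_0^{-1}$, with $\gamma\in\Gamma\setminus\{\Id\}$ and $\|\gamma\|\le\ell^{C\kappa}$. There are at most $\ell^{C\kappa}$ such $T$.

The only scalar in $G$ is $\Id$, and $\Gamma$ is discrete, so $\dist(\gamma,\R\Id)$ is bounded below. Hence $\dist(T,\R\Id)\ge\ell^{-C\kappa}$. Summing (\ref{sublevel}) gives a bound $\ell^{C\kappa-c_4/3}$. This proves the claim for $\kappa$ small.

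3) {\it From the scale $\ell$ to the scale $\ell^+=\ell^{1+\kappa/2}$.} Put $s=\ell^{1+\kappa}$. Put $M=\lceil s^2\rceil$ if $\bar\zeta=0$, and $M=\lceil s\rceil$ otherwise. Let $n\ge M$, and let $\cM$ be a random increasing set of pairs in $[0,n)^2$ with $x'_{t'}\in\cK(\ell)x_t$. We show that, after removing $O(n\ell^{-c'})$ pairs on average, with $c'>0$, all pairs satisfy $x'_{t'}\in\cK(\ell^+)x_t$.

Cut time into windows $[jM,jM+M)$, and let $t_0$ denote the beginning of the window of $t$. We remove a pair $(t,t')$ in the following cases:

(i) $|Z_t-Z_{t_0}|>s^{1+\beta}$, or the same holds for $Z'$ and $t'$;

(ii) $a_\ell^{-1}x_t\in\cE_\ell$;

(iii) the window of $t$ contains more than $M^2s^{-3\beta}$ pairs of times $t_1,t_2$ with $|Z_{t_1}-Z_{t_2}|\le s^{1-4\beta}$.

Each condition concerns a single stationary trajectory. Condition (i) has probability $O(s^{-2\beta})$ by Chebyshev's inequality, and (ii) is controlled by step 2). The expected number of pairs in (iii) is $O(M^2s^{-4\beta})$. This follows from Lemma \ref{ent} if $\bar\zeta=0$, and from Chebyshev's inequality otherwise. So (iii) has probability $O(s^{-\beta})$.

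Group the remaining pairs according to the windows of $t$ and $t'$. By monotonicity there are at most $4n/M$ groups. We remove the groups with fewer than $Ms^{-\beta}$ pairs. The total number of removed pairs is as announced.

In a surviving group, $\dim G+1$ of the positions $Z_t$ are pairwise at distance at least $s^{1-4\beta}$. Otherwise all positions would lie in $2\dim G$ intervals of length $s^{1-4\beta}$, and (iii) would hold by the Cauchy-Schwarz inequality.

Take two pairs of the group, with $x'_{t'_i}=h_ix_{t_i}$ and $h_i=k_i\exp R_i\in\cK(\ell)$ for $i=1,2$. Put $w=Z_{t_2}-Z_{t_1}$ and $w'=Z'_{t'_2}-Z'_{t'_1}$. The element $h_2^{-1}g_{w'}h_1g_{-w}$ fixes $x_{t_2}$. Since (i) and (ii) fail, step 1) shows that it is the identity. By (\ref{resc}) and the injectivity of the coordinates,
$$k_2=g_{w'}k_1g_{-w},\qquad R_2=\Ad(g_w)R_1.$$

Fix the first pair and vary the second. Looking at the action on $\fh$, we get $(k_2)_{22}=\pm((k_1)_{22}-w(k_1)_{21})$. Hence $|w(k_1)_{21}|\le3$. Some $w$ has $|w|\ge s^{1-4\beta}/2$, so $|(k_1)_{21}|\le1/\ell^+$.

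The polynomial $w\mapsto\Ad(u_w)R_1$ has degree at most $\dim G$. It is bounded by $\delta_0$ at $\dim G+1$ points of $[-2s^{1+\beta},2s^{1+\beta}]$ which are $s^{1-4\beta}$-separated. By Lagrange interpolation, its derivative is at most $s^{C\beta-1}$ on this interval. For $|w|\le\ell^+$ it is therefore bounded by $\delta_0+\ell^+s^{C\beta-1}\le1$. So $h_1\in\cK(\ell^+)$.

4) {\it Conclusion.} Suppose that $F$ is loosely Bernoulli. Put $\ell_{i+1}=\ell_i^+$, with $\ell_0$ so large that the removed proportions in step 3) add up to less than $1/4$. For a large $j$, let $n$ be the value of $M$ attached to $\ell=\ell_j$. Apply Lemma \ref{match} with $\cO=\cK(\ell_0)$, then step 3) for $\ell_0,\dots,\ell_j$. With probability at least $1/2$, some pair survives.

At the last step there is a single window. So a surviving pair gives $x'=g_{w'}hg_{-w}x$ with $h\in\cK(\ell)$ and $|w|,|w'|\le\ell^{1+2\kappa}$. By (\ref{resc}),
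$$a_\ell^{-1}x'=k^*\exp(R^*)\,a_\ell^{-1}x.$$
Since $\fr\ne0$, the elements $k^*\exp R^*$ allowed by (\ref{resc}) form a set of Haar measure at most $\ell^{C\kappa-1/2}$. As $x,x'$ are independent with law $\mu$, the probability of this event tends to $0$ as $j\to\infty$. This is a contradiction.
\end{proof}

\begin{cor}\label{classif}
Let $G$ be a connected noncompact simple Lie group with trivial centre, $\Gamma$ a lattice and $(g_t)$ an unbounded one-parameter subgroup. For a centered walk as in Subsection \ref{walk}, the following are equivalent:

a) $F$ is Bernoulli;\quad b) $F$ is loosely Bernoulli;\quad c) $G\simeq\PSL(2,\R)$ and $(g_t)$ is unipotent.
\end{cor}
\begin{proof}
Theorem \ref{main} gives c) $\Rightarrow$ a), and a) $\Rightarrow$ b) is clear. Assume b). The flow is ergodic by Moore's theorem. The walk satisfies an almost sure invariance principle with error $O(n^{1/2-\epsilon})$ \cite{DP}. For such walks, Rudolph \cite{Ru2} proved that $F$ is not loosely Bernoulli if the flow has positive entropy. So the entropy is zero, and all eigenvalues of $\Ad g_1$ have modulus $1$. By Theorem \ref{other}, $G\simeq\PSL(2,\R)$. In this group, an unbounded one-parameter subgroup with such eigenvalues is unipotent.
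\end{proof}

\subsection{\bf Horocyclic scenery and nonzero drift}

\begin{thm}\label{drift}
Let $(g_t)$ be the horocycle flow on $\SL(2,\R)/\Gamma$, for a lattice $\Gamma$. For every walk as in Subsection \ref{walk} with $\bar\zeta\ne0$, the map $F$ is not Bernoulli.
\end{thm}
\begin{proof}
Suppose that $F$ is Bernoulli, so that $t'=t$ in Lemma \ref{match}. We repeat steps 3) and 4) above, with $M=\lceil s\rceil$ and
$$\cK(\ell)=\Bigl\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL(2,\R):\ |b|\le1,\ |a-1|,|d-1|\le\ell^{-1/3},\ |c|\le\ell^{-4/3}\Bigr\}.$$
For $h\in\cK(\ell)$ we have $\|\tilde h-\Id\|=O(\ell^{-1/3})$.

Now let $\cE_\ell$ be the set of points fixed by an element, other than $\Id$, within $\ell^{-1/4}$ of $\Id$. Its measure is bounded by a negative power of $\ell$, by the discreteness of $\Gamma$ and the estimate from \cite{KM2}. Condition (i) is replaced by
$$|Z_t-Z_{t_0}-\bar\zeta\,(t-t_0)|>s^{1/2+\beta},\quad\text{or the same for }Z'.$$
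It still has probability $O(s^{-2\beta})$. The other removals are unchanged.

For two surviving times of a window, we now have $|w|=O(s)$ and $|w'-w|\le4s^{1/2+\beta}$. So, for $\kappa$ small,
\begin{equation}\label{near}
\tilde h_2^{-1}\,u_{(w'-w)/\ell}\,\bigl(u_{w/\ell}\,\tilde h_1\,u_{-w/\ell}\bigr)
\end{equation}
is within $\ell^{-1/4}$ of $\Id$. It fixes $a_\ell^{-1}x_{t_2}\notin\cE_\ell$, hence $h_2=u_{w'}h_1u_{-w}$.

Let $a,b,c,d$ be the entries of $h_1$. The second column of $h_2$ has entries $b-aw+w'(d-cw)$ and $d-cw$. Both are bounded by $2$, so
$$|(d-a)w-cw^2|=O(s^{1/2+\beta}).$$
Interpolation at three $s^{1-4\beta}$-separated values of $w$ gives $|d-a|\le s^{C\beta-1/2}$ and $|c|\le s^{C\beta-3/2}$. Since $ad=1+bc$ and $a,d>0$, it follows that $|a-1|$ and $|d-1|$ are $O(s^{C\beta-1/2})$. Thus $h_1\in\cK(\ell^+)$, which completes step 3).

In step 4), consider a time which survives the last scale. The estimate for (\ref{near}), with $h_2=\Id$, shows that $a_\ell^{-1}x'$ is within $O(\ell^{-1/4})$ of $a_\ell^{-1}x$. For independent $x,x'$, the probability of this event tends to $0$. This is again a contradiction.
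\end{proof}

\begin{rems}
1) Theorems \ref{main} and \ref{drift} apply to finitely supported random walks on $\Z^d$ in the scenery generated by commuting maps $u_{s_1},\dots,u_{s_d}$. The function $\zeta$ is then the scalar product of the step with $(s_1,\dots,s_d)$, assumed to be non constant. Actions of multidimensional unipotent groups are not covered by Theorem \ref{other}.

2) By Ornstein's isomorphism theorem, the $T,T^{-1}$ transformations of all horocycle maps of finite volume are isomorphic to the $(\frac12,\frac12)$ Bernoulli shift. Their isomorphism class therefore keeps no trace of the lattice.
\end{rems}

\begin{thebibliography}{99}

\bibitem{AR} L. M. Abramov, V. A. Rokhlin, The entropy of a skew product of measure-preserving transformations, Amer. Math. Soc. Transl. (2) 48 (1965).

\bibitem{AS} R. Adler, P. Shields, Skew products of Bernoulli shifts with rotations, Israel J. Math. 12 (1972).

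\bibitem{Au} T. Austin, Scenery entropy as an invariant of RWRS processes, arXiv:1405.1468.

\bibitem{Bo} E. Bolthausen, A central limit theorem for two-dimensional random walks in random sceneries, Ann. Probab. 17 (1989).

\bibitem{Bow} R. Bowen, Equilibrium states and the ergodic theory of Anosov diffeomorphisms, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{CC} G. Cohen, J.-P. Conze, On the quenched functional CLT in random sceneries, arXiv preprint, April 2021.

\bibitem{DP} M. Denker, W. Philipp, Approximation by Brownian motion for Gibbs measures and flows under a function, Ergodic Theory Dynam. Systems 4 (1984).

\bibitem{DDKN} D. Dolgopyat, C. Dong, A. Kanigowski, P. N\'andori, Flexibility of statistical properties for smooth systems satisfying the central limit theorem, Invent. Math. 230 (2022).

\bibitem{DK} C. Dong, A. Kanigowski, Bernoulli property for certain skew products over hyperbolic systems, Trans. Amer. Math. Soc. 375 (2022).

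\bibitem{DQ} C. Dong, Q. Qiao, Bernoulli property for skew products of exponentially mixing systems over Anosov bases, arXiv:2610.26018.

\bibitem{Do} M. Doucette, The Bernoulli property for $\PSL_2\R$ skew products over exponentially mixing base, arXiv:2609.08017.

\bibitem{Fe} J. Feldman, New $K$-automorphisms and a problem of Kakutani, Israel J. Math. 24 (1976).

\bibitem{GH} Y. Guivarc'h, J. Hardy, Th\'eor\`emes limites pour une classe de cha\^{\i}nes de Markov et applications aux diff\'eomorphismes d'Anosov, Ann. Inst. H. Poincar\'e Probab. Statist. 24 (1988).

\bibitem{dHS} F. den Hollander, J. Steif, Mixing properties of the generalized $T,T^{-1}$-process, J. Anal. Math. 72 (1997).

\bibitem{Kal} S. Kalikow, $T,T^{-1}$ transformation is not loosely Bernoulli, Ann. of Math. 115 (1982).

\bibitem{KRV} A. Kanigowski, F. Rodriguez Hertz, K. Vinhage, On the non-equivalence of the Bernoulli and $K$ properties in dimension four, J. Mod. Dyn. 13 (2018).

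\bibitem{KVW} A. Kanigowski, K. Vinhage, D. Wei, Kakutani equivalence of unipotent flows, Duke Math. J. 170 (2021).

\bibitem{Kat} A. Katok, Smooth non-Bernoulli $K$-automorphisms, Invent. Math. 61 (1980).

\bibitem{KS} H. Kesten, F. Spitzer, A limit theorem related to a new class of self-similar processes, Z. Wahrsch. Verw. Gebiete 50 (1979).

\bibitem{KM1} D. Kleinbock, G. Margulis, Flows on homogeneous spaces and Diophantine approximation on manifolds, Ann. of Math. 148 (1998).

\bibitem{KM2} D. Kleinbock, G. Margulis, Logarithm laws for flows on homogeneous spaces, Invent. Math. 138 (1999).

\bibitem{KMT} J. Koml\'os, P. Major, G. Tusn\'ady, An approximation of partial sums of independent RV's and the sample DF. I, Z. Wahrsch. Verw. Gebiete 32 (1975).

\bibitem{Ma} K. Marton, A simple proof of the blowing-up lemma, IEEE Trans. Inform. Theory 32 (1986).

\bibitem{No} M. Nowak, Bernoullicity of some skew products with hyperbolic base and Kochergin flow in the fiber, arXiv:2601.17630.

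\bibitem{Or} D. Ornstein, Ergodic theory, randomness, and dynamical systems, Yale University Press, 1974.

\bibitem{ORW} D. Ornstein, D. Rudolph, B. Weiss, Equivalence of measure preserving transformations, Mem. Amer. Math. Soc. 37 (1982), no. 262.

\bibitem{Ra1} M. Ratner, Horocycle flows are loosely Bernoulli, Israel J. Math. 31 (1978).

\bibitem{Ra2} M. Ratner, The Cartesian square of the horocycle flow is not loosely Bernoulli, Israel J. Math. 34 (1979).

\bibitem{Ru1} D. Rudolph, Classifying the isometric extensions of a Bernoulli shift, J. Anal. Math. 34 (1978).

\bibitem{Ru2} D. Rudolph, Asymptotically Brownian skew products give non-loosely Bernoulli $K$-automorphisms, Invent. Math. 91 (1988).

\end{thebibliography}

\end{document}
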